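\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[A Sard theorem for the fractional obstacle problem]
{A Sard theorem for the singular set in the fractional obstacle problem, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the obstacle problem $\min\{(-\Delta)^su,\,u-\vf+t\}=0$ in $\R^n$, where $0<s<\frac12$ and $\vf$ is smooth and superharmonic in $\{\vf>0\}$. We prove that, in every dimension, the free boundary is smooth for all $t$ outside a set of Hausdorff dimension zero. This establishes, for this problem, the one-parameter form of Schaeffer's conjecture. The main step is to show that the solution can be approximated within $\ve$, across all singularities, by semialgebraic functions of complexity $\ve^{-o(1)}$.
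\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

This paper asks how often singular points occur in the obstacle problem for the fractional Laplacian. Let $\vf\in C^\infty(\R^n)$. For $0<t<\max\vf$, let $u_t$ solve
\begin{equation}\label{pb}
\min\bigl\{u_t-\vf+t,\ (-\Delta)^su_t\bigr\}=0\quad\text{in }\R^n,\qquad \lim_{|x|\to\infty}u_t(x)=0 .
\end{equation}
We write $\Lambda_t=\{u_t=\vf-t\}$ for the contact set and $\Gamma_t=\p\Lambda_t$ for the free boundary. We assume that
\begin{equation}\label{hyp}
\varnothing\ne\{\vf>0\}\subset\subset\R^n,\qquad \Delta\vf\le0\quad\text{in }\{\vf>0\}.
\end{equation}
This is the hypothesis of Barrios, Figalli and Ros-Oton \cite{BFR}. It corresponds to the nondegeneracy assumption in the classical obstacle problem.

\subsection{Known results}
Caffarelli, Salsa and Silvestre \cite{CSS} showed that the \emph{regular} points, where the solution leaves the obstacle at the rate $r^{1+s}$, form an open subset of the free boundary. This subset is a $C^\infty$ hypersurface \cite{JN,KRS}. At \emph{singular} points the contact set has zero density. Garofalo and Ros-Oton \cite{GR}, extending \cite{GP}, proved that blow-ups at these points are unique polynomials, and that the singular set lies in countably many $C^1$ manifolds. Under \eqref{hyp}, every point that is not regular is singular and has a quadratic blow-up \cite{BFR}.

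The singular set can have the same dimension as the whole free boundary, but it is expected to be rare. For the classical obstacle problem this is Schaeffer's conjecture \cite{Sc}. Its one-parameter form asks that, in a \emph{given} monotone family of solutions, almost every free boundary be smooth. This was proved in $\R^2$ by Monneau \cite{Mo}, and in $\R^3$ and $\R^4$ by Figalli, Ros-Oton and Serra \cite{FRS}. The recent preprints of Kim \cite{Ki} and Hu \cite{Hu} treat $\R^5$ and $\R^6$. For the fractional problem the question was first studied in \cite{FR}. It was settled for $n\le3$, without the sign condition in \eqref{hyp}, in \cite{FT} for $s=\frac12$ and in \cite{CC} for all $s$. For the Stefan problem, which is parabolic, Long \cite{Lo} has recently shown that the singular times have dimension zero in all dimensions; see also \cite{CF}.

The elliptic results rest on expansions of some finite order at singular points, and this restricts the dimension. The same happens in Sard's theorem, which needs $n$ derivatives in $\R^n$. Expansions of all orders are not available here, since already the first blow-up may be approached more slowly than any power \cite{FSe,FJ}.

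\subsection{Main results}
For $s<\frac12$ we remove the restriction on the dimension.

\begin{thrm}\label{main}
Let $n\ge2$ and $0<s<\frac12$, and let $\vf\in C^\infty(\R^n)$ satisfy \eqref{hyp}. Let $\mathcal S$ be the set of those $t$ for which $\Gamma_t$ contains a point that is not regular. Then, for every compact interval $I\subset(0,\max\vf)$, the set $\mathcal S\cap I$ has upper Minkowski dimension zero.

In particular, $\Gamma_t$ is a compact $C^\infty$ hypersurface for all $t$ outside a relatively closed set of Hausdorff dimension zero.
\end{thrm}

Yomdin observed that Sard's theorem needs only good semialgebraic approximations, which smoothness happens to provide; see \cite{YC}. We show that $u_t$ has such approximations, although it is only $C^{1+s}$. A semialgebraic set has \emph{complexity} at most $D$ if it is a Boolean combination of sign conditions on polynomials whose degrees add up to at most $D$. The complexity of a function is that of its graph.

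\begin{thrm}\label{approx}
In the setting of Theorem \ref{main}, let $K\subset\{\vf>0\}$ be compact and let $\delta>0$. For all small $\ve$ there is a semialgebraic function $f$ of complexity at most $\ve^{-\delta}$ such that $|u_t(x)-f(t,x)|\le\ve$ on $I\times K$.
\end{thrm}

This also gives information for every $t$, singular or not.

\begin{cor}\label{comp}
In the same setting, for $t\in I$ and $0<\ve<1$, at most $C\ve^{-\delta}$ connected components of $\Lambda_t$ contain a ball of radius $\ve$. The constant $C$ is independent of $t$ and $\ve$.
\end{cor}

The proof uses the extension of \cite{CS}. Above the thin space the solution is smooth and easy to approximate, and we must descend from there. Since $s<\frac12$, a thin neighbourhood of the free boundary has polynomially small capacity. A Green function for an approximate contact set therefore improves an approximation by a power of $\ve$, as in Newton's method. We deduce that one can descend with any prescribed accuracy, provided that every rescaling of the solution is within some power of $\ve$ of a model for which one can already descend. The models are built in three rounds: half-spaces, then cylinders, then paraboloids. The last two are not explicit, which allows for slow convergence to the blow-up.

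We use both $s<\frac12$ and \eqref{hyp} in an essential way. In particular, our results do not cover the Signorini problem, the classical obstacle problem, or points of higher frequency such as those in \cite{FrS}.

\subsection{Plan of the paper}
Section \ref{s2} collects facts on the zero obstacle problem, and Section \ref{s3} treats semialgebraic approximation. In Section \ref{s4} we make the descent precise and carry out the Newton iteration. In Section \ref{s5} we show how a single solution can serve as a model. Section \ref{s6} describes solutions near singular points. The main results are proved in Section \ref{s7}.

\section{Preliminaries: the case of zero obstacle}\label{s2}

\subsection{Notation}
We fix $s\in(0,\frac12)$ and $\beta\in(2s,1)$. Let $a=1-2s$ and $L_a=\operatorname{div}(|y|^a\nabla\,\cdot\,)$. Points of $\R^{n+1}$ are $X=(x,y)$, and functions are even in $y$. The ball $B_r(x)\subset\R^{n+1}$ is centred at $(x,0)$, and $B_r'(x)$ is its trace on $\{y=0\}$. A \emph{solution} is a function $v\not\equiv0$ with $L_av=0$ for $y>0$ and
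\[
v\ge0,\qquad \mu_v:=-\lim_{y\downarrow0}y^a\p_yv\ge0,\qquad v\mu_v=0\qquad\text{on }\{y=0\}.
\]
We set
\[
\|w\|_{x,r}=\sup_{B_r(x)}|w|,\quad \|w\|=\|w\|_{0,1},\quad S_R=B_R'\times[0,2],\quad T_R=B_R'\times[1,2].
\]
The rescalings $v_{x,\rho}(X)=v((x,0)+\rho X)$ are the \emph{blocks} of $v$. The letter $e$ denotes a unit vector of $\R^n$.

Throughout, $\ve\downarrow0$ is a parameter and $L=\log(1/\ve)$. Functions, sets and radii may depend on $\ve$. Exponents, numbers of variables and constants $C$ do not. We write $A\lesssim B$ if $A\le\ve^{-o(1)}B$, and $A\approx B$ if also $B\lesssim A$. A quantity is \emph{negligible} if it is $O(\ve^M)$ for every $M$. A \emph{class} $\cC$ is a family of sets $\cC_\ve$ of solutions. Estimates for a class are uniform over its members. We say that $\cC$ is \emph{close to} a class $\cL$ if there is $\alpha>0$ such that, for small $\ve$, each $v\in\cC_\ve$ satisfies $|v-U|\le\ve^\alpha\|U\|$ on $S_{L^3}$ for some $U\in\cL_\ve$.

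We use two elementary principles repeatedly.
\begin{itemize}
\item[(D)] To construct an object with a bound $\ve^{-o(1)}$, it suffices to construct, for each $\delta>0$, one with the bound $\ve^{-C\delta}$, where $C$ is independent of $\delta$. One then lets $\delta\to0$ slowly with $\ve$.
\item[(U)] Suppose that, for every sequence $\ve_j\to0$ and every choice of one object for each $\ve_j$, a bound $\ve^{-o(1)}$ holds along a subsequence. Then it holds uniformly over all choices.
\end{itemize}

\subsection{Known facts}
We refer to \cite{CSS}, \cite[Section 2]{FS} and \cite[Sections 3 and 4]{GR} for (F1)--(F3), and to \cite{FJK,FKS} for the linear theory of $L_a$.

\smallskip
(F1) If $v$ is a solution in $B_1$, then $v$, $\nabla_xv$ and $y^a\p_yv$ are bounded in $C^{\alpha_0}(B_{1/2}\cap\{y\ge0\})$ by $C\|v\|$, for some $\alpha_0\in(0,1)$. By interpolation, if two bounded solutions differ by $\tau$, their tangential gradients and their fluxes $\mu$ differ locally by $O(\tau^{\alpha_0/2})$. For solutions $v,v'$, the functions $|v|$, $|v-v'|$ and $|\p_ev|$ are $L_a$-subharmonic.

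(F2) The frequency $N(v,x,r)=r\int_{B_r(x)}|y|^a|\nabla v|^2\big/\int_{\p B_r(x)}|y|^av^2$ is nondecreasing in $r$. It is the derivative, with respect to $\log r$, of the logarithm of the weighted $L^2$ mean of $v$ on $\p B_r(x)$. It is continuous under local uniform convergence of solutions. If it is constant on an interval, then $v$ is homogeneous about $x$.

(F3) The values of $N(v,x,0^+)$ in $[0,2]$ are $0$, $2s$, $1+s$ and $2$. The first occurs when $v(x,0)>0$ and the second when $\mu_v(x)>0$. Up to rotations and positive multiples, the only homogeneous solution of degree $1+s$ is
\[
h=\Bigl(x_n+\sqrt{x_n^2+y^2}\Bigr)^s\Bigl(x_n-s\sqrt{x_n^2+y^2}\Bigr).
\]
Homogeneous solutions of degree $2$ are polynomials, and their contact sets are proper subspaces of $\R^n$. The points of frequency $1+s$ or $2$ form a set of Hausdorff dimension at most $n-1$.

(F4) If $\|v-h\|$ is small enough, then at each free boundary point $z\in B'_{1/2}$ we have $|v(z+X)-c_zh(O_zX)|\le C|X|^{1+s+\alpha_0}$, with $c_z\in[\frac12,2]$ and $O_z$ a rotation of $\R^n$. This is the decay given by the epiperimetric inequality \cite{Ge}; we decrease $\alpha_0$ if necessary.

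\smallskip
We call $v$ \emph{$R$-admissible} if it is a solution in $B_{4R}$ with $N(v,x,r)\le3$ whenever $B_r(x)\subset B_{4R}$. Let $v,v'$ be $R$-admissible, with $L^2\le R\le L^3$. Comparison with translates of the supersolution $(5-y^2)\sum_i\cosh(x_i/2)$ gives
\begin{equation}\label{slab}
\sup_{S_{R/2}}|v-v'|\le\sup_{T_R}|v-v'|+Ce^{-cR}(\|v\|+\|v'\|),\qquad \|v\|\approx\sup_{T_R}|v|.
\end{equation}

\subsection{Frequencies below two}
Call $P=1$ and $P=-|y|^{2s}$ the \emph{pure profiles}. By (F1) there is $c_0>0$ with the following property. If a solution is within $10c_0$ of $P$ on $S_R$, then $v\ge\frac12$, respectively $\mu_v\ge s$, on $B'_{R-2}$. Let $\cP$ be the class of solutions with $|v-\lambda P|\le c_0\lambda$ on $S_{L^3}$ for some $\lambda>0$ and some pure profile. Let $\cR$ consist of $\cP$ and all rotations and positive multiples of blocks of $h$.

\begin{lemma}\label{regular}
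Let $\eta=\eta(\ve)\to0$ slowly enough. Let $v$ range over solutions in $B_2$, and let $\rho\le\ve^\theta$ with $\theta>0$.
\begin{itemize}
\item[(a)] If $N(v,0,1)\le1$, then $|v_{0,\rho}-\lambda P|\lesssim\rho^{\alpha_0}\lambda$ on $S_{L^3}$ for some $\lambda>0$ and some pure profile $P$.
\item[(b)] The blocks $v_{0,\rho}$ with $N(v,0,1)\le2-\eta$ form a class close to $\cR$.
\end{itemize}
\end{lemma}

\begin{proof}
Normalize $v$ by $\|v\|_{0,1/2}=1$. In case (a), compactness and (F3) give $v(0)+\mu_v(0)\ge c$. The claim then follows from (F1).

For (b), first fix $\eta$. Let $d$ be the distance from $0$ to the free boundary, truncated at $1$. Compactness and (F3) give $c_\eta>0$ with two properties. First, $N(v,0,c_\eta d)\le1$. Indeed, normalized limits of $v_{0,d}$ are $L_a$-harmonic in $B_1$ or vanish on $B_1'$, so their frequency at the origin is $0$ or $2s$. Second, if $d\le c_\eta$, then (F4) applies to a rotated multiple of $v_{0,r}$ for some $r\ge4c_\eta$.

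Now take $\eta(\ve)$ so that all constants depending on $\eta$ are at most $L$, and fix a small $\sigma>0$. If $d\ge\rho^{1-\sigma}$, then $v_{0,\rho}\in\cP$ by (a). Otherwise (F4) approximates $v_{0,\rho}$ with relative error $\lesssim\rho^{(1-\sigma)(1+s+\alpha_0)-(1+s)}$, because $\|h\|_{x,\rho}\ge c\rho^{1+s}$ for every $x$.
\end{proof}

The next lemma is a Federer-type covering argument. Much finer bounds for the free boundary itself are in \cite{FS}.

\begin{lemma}\label{cover}
There are $c,C>0$ such that the following holds. Let $v$ be a solution in $B_5$ with $N(v,x,2)\le2+c$ for $|x|\le2$. Then, for $0<r<1$, the set $Z_r=\{|x|\le1:N(v,x,r)\ge1\}$ is covered by $Cr^{\beta-n}$ balls of radius $r$.
\end{lemma}

\begin{proof}
We claim that, for small $c$, the set $Z_c$ is covered by balls with centres in $\overline{B_1'}$ and radii $r_i\in[c,\frac12]$ such that $\sum r_i^{n-\beta}\le1$. Otherwise, take normalized counterexamples $v_j\to v$ with $c_j\to0$. The limit has frequency at most $2$. By (F3), the compact set $\{|x|\le1:N(v,x,0^+)\ge1\}$ has a finite cover of the required kind by open balls. By (F2) these balls cover $Z_{c_j}(v_j)$ for large $j$, a contradiction.

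Now rescale and repeat in each ball, stopping when the radius is below $r/c$. The final radii are comparable to $r$, and still $\sum r_i^{n-\beta}\le1$.
\end{proof}

\section{Tame functions}\label{s3}

A semialgebraic set or function is \emph{simple} if its complexity is $\ve^{-o(1)}$. A function is \emph{tame} if, for each $M$, it is within $\ve^M$ of a simple function.

For a fixed number of variables, cylindrical decomposition has polynomial complexity \cite{BPR}. Hence sets defined from simple ones by a fixed first order formula are simple. Moreover, simple sets have $\ve^{-o(1)}$ components, and their projections have simple sections.

Suppose that $F$ is defined on a box with sides $\ell_i$, and that $|\p^jF|\le C_j\ve^{-C}\ell^{-j}$ for all multi-indices $j$, with $C$ independent of $j$. Then $F$ is tame. To see this, cut each side into $\ve^{-\delta}$ parts, take Taylor polynomials of high fixed degree, and apply (D). We say that such an $F$ is \emph{smooth on the box}.

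We shall need to integrate tame functions. A sum of many algebraic functions can have exponentially large degree, so we first replace them by rational ones. The proof combines a quantitative form of Thom's encoding of roots \cite{BPR} with rational cutoffs, in the spirit of \cite{Ne}.

\begin{lemma}\label{rational}
Let $F:\R^k\to[-1,1]$ have complexity at most $D$, let $0<\tau<\frac12$, and put $Q=2+D\log(1/\tau)$. There is a partition of $\R^k$ into semialgebraic sets, on each of which $F$ is within $C\tau$ of a rational function. The number of sets, their complexity and the degrees are at most $Q^{C(k)}$.
\end{lemma}

\begin{proof}
After a first partition, $z=F(\xi)$ is a root of a polynomial $P$ of degree $d\le D$, whose coefficients are rational in $\xi$ and have maximal modulus $1$. Expanding $P$ at $z$ shows that $\max_{j\ge1}|P^{(j)}(z)|\ge\frac17$.

Put $p_0(w)=w$ and $t_0=1$. For $1\le j\le d$, put $p_j=P^{(j)}$ and $t_j=\frac14|p_j(z)|+\tau^d/30$. We claim that if $w$ is a complex root with $|p_j(w)-p_j(z)|\le t_j$ for all $j$, then $|w-z|\le\tau$. Let $\ell=w-z$ and $A=\max_{j\ge1}|\ell^jp_j(z)|$. Every polynomial $f$ satisfies
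\[
\ell f'(z)=\sum_{i\ge0}\frac{\mathsf B_i}{i!}\,\ell^i\bigl(f^{(i)}(w)-f^{(i)}(z)\bigr),
\]
where the Bernoulli numbers obey $\sum|\mathsf B_i|/i!\le2$. Apply this to $P$ and its derivatives, and recall that $P(w)=P(z)=0$. We get $A\le A/2+\tau^d/15$. Since $A\ge|\ell|^d/7$, the claim follows.

For each $j$, choose a real $c_j$ and $r_j\in[t_j/8,t_j/2]$ with $|p_j(z)-c_j|\le r_j/2$, such that no root $w$ has $\bigl||p_j(w)-c_j|/r_j-1\bigr|\le1/(8d)$. We have $|p_j(z)|\le(d+1)!$, and there are at most $d$ roots. So $c_j$ and $r_j$ can be taken from fixed geometric grids with $Q^C$ elements. Partition $\R^k$ according to the first possible choice for each $j$. This involves $Q^C$ conditions of complexity $Q^C$.

On each piece let
\[
\psi(w)=\prod_{j=0}^d\Bigl(1+\Bigl(\frac{p_j(w)-c_j}{r_j}\Bigr)^{q}\Bigr)^{-1},
\]
with an integer $q$ of size $Q^C$. If a root $w$ satisfies $|p_j(w)-c_j|<r_j$ for all $j$, as $z$ does, then $\psi(w)=1+O(\tau/d)$, and $|w-z|\le\tau$ by the claim. At the other roots, $(1+|w|)\psi(w)=O(\tau/d)$. Hence $\sum w\psi(w)/\sum\psi(w)=z+O(\tau)$, where the sums run over all roots with multiplicity. Both sums are traces of rational functions of the companion matrix of $P$. They are therefore rational in $\xi$, of degree at most $Q^C$.
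\end{proof}

\begin{prop}\label{integral}
If $F(\xi,x)$ is tame and $|F|\le\ve^{-C}$, then $\int_{|x|\le\ve^{-C}}F(\xi,x)\,dx$ is tame.
\end{prop}

\begin{proof}
We may assume that $F$ is simple and that $x$ is a single variable. Fix $M$ and $\delta$, and then a large integer $j$. For each $\xi$, cut the range of $x$ into $\ve^{-o(1)}$ intervals, with simple endpoints, on which $F$ is $C^{j+1}$ and its derivatives up to order $j+1$ have constant sign. On such an interval $|\p_x^jF|\le C_j\ve^{-C}d^{-j}$, where $d$ is the distance to the endpoints.

Discard a fraction $\ve^{M+2C+1}$ at both ends. Cut the rest into $O(L)$ Whitney intervals, and each of these into $\ve^{-\delta}$ equal parts. If $j$ is large, a quadrature rule of order $j$ on these parts gives the integral within $\ve^M$. It is a sum of at most $\ve^{-2\delta}$ uniformly simple functions of $\xi$. Apply Lemma \ref{rational} to each of them after normalization, and take the common refinement of the partitions. The resulting sum has complexity $\ve^{-C(k)\delta}$, and (D) concludes the proof.
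\end{proof}

\section{Resolvable classes and a Newton iteration}\label{s4}

\subsection{Resolvable classes}
A function $w$ on $S_R$ is \emph{$\tau$-compatible} with a solution $v$ if $|w|\le1$, $L_aw=0$ for $y>0$, $w$ is $L_a$-harmonic across $\{v(\cdot,0)>\tau\|v\|\}$, and $w$ vanishes continuously on $\{\mu_v>\tau\|v\|\}$. Below, $\xi\in\R^k$ is a parameter and $k$ is arbitrary.

\begin{dfn}\label{def}
A class $\cC$ is \emph{resolvable at level $\nu>0$ with index $m\ge1$} if it has the following two properties. In each, we ask for a radius $R$ with $L^2\le R=o(L^3)$, a simple set $\Xi$ of parameters, and a simple function $F(\xi,y)$.

\smallskip
{\rm(R1)} Given simple $g(\xi,X)$ and $\tau(\xi)>0$, there are $R,\Xi,F$ such that:
\begin{itemize}
\item $\xi\in\Xi$ if some $U\in\cC$ has $|U-g|\le\tau$ on $T_R$ and $\tau\ge\ve^\nu\|U\|$;
\item if $\xi\in\Xi$ and $v$ is $R$-admissible with $|v-g|\le\tau$ on $T_R$, then
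\[
|v(0,y)-F(\xi,y)|\lesssim\tau\qquad\text{for }0\le y\le1.
\]
\end{itemize}

{\rm(R2)} Given $0<b\le\nu/m$, $M>0$, and simple $g(\xi,X)$, $q(\xi,X)$, there are $R,\Xi,F$ such that:
\begin{itemize}
\item $\xi\in\Xi$ if some $U\in\cC$ has $|U-g|\le\ve^{mb}\|U\|$ on $T_R$;
\item if $\xi\in\Xi$, $v$ is $R$-admissible with $|v-g|\le\ve^{mb}\|v\|$ on $T_R$, and $w$ is $\ve^{mb}$-compatible with $v$, then
\[
|w(0,y)-F(\xi,y)|\lesssim\cE(1)+\ve^b\cE(\ve^{mb})+\ve^M\qquad\text{for }\ve^b\le y\le1,
\]
where $\cE(r)=\sup_{B_R'\times[r,2]}|w-q(\xi,\cdot)|$.
\end{itemize}
The class is \emph{fully resolvable} with index $m$ if this holds at every level.
\end{dfn}

Property (R1) recovers a solution from its values on $T_R$, essentially without loss. Property (R2) improves an approximation $q$ of a solution of the linearized problem. We say that the construction \emph{succeeds} when $\xi\in\Xi$. Note that $\cC$ only guarantees success. The error bounds hold for all admissible $v$.

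One may always increase $R$ and $m$, and decrease $\nu$. By adding $x$ to the parameters we can apply (R1) and (R2) to blocks centred at $x$, and so obtain simple functions of $(\xi,x,y)$. We shall compose a bounded number of such steps. In doing so, we first define all the functions. We then choose the radii, going from the last step to the first, and require success at all centres used. This is a simple condition on $\xi$, and the total radius is still $o(L^3)$.

\begin{lemma}\label{union}
Fix a level and an index.
\begin{itemize}
\item[(a)] The rotations and positive multiples of the members of a resolvable class form a resolvable class.
\item[(b)] Suppose that, for every small $\delta>0$, $\cC_\ve$ is a union of at most $\ve^{-C\delta}$ sets. Suppose also that each class obtained by choosing one of these sets for every $\ve$ is resolvable. Then $\cC$ is resolvable.
\item[(c)] The class $\cP$ is fully resolvable with index $1$.
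\end{itemize}
\end{lemma}

\begin{proof}
For (a), add the rotation and the multiple to the parameters, and choose values for which the construction succeeds. For (b), perform the construction for each set and keep the first one that succeeds. Then use (U) and (D); the same reasoning applies to the bound $R=o(L^3)$.

For (c), suppose that $w$ is bounded by $1$ and $L_a$-harmonic in $S_{L^2}$, with zero Dirichlet or zero Neumann data on all of $B'_{L^2}$. Up to a negligible error,
\begin{equation}\label{pure}
w(0,y)=\int_{B'_{L^2/2}}\mathsf K(x,y)\,w(x,2)\,dx,\qquad 0\le y\le1,
\end{equation}
where $\mathsf K$ is the corresponding Poisson kernel of the slab. This kernel is H\"older continuous, and smooth on the boxes $\{\text{unit cube}\}\times[r,2r]$, $r\le\frac12$. So it is tame.

Let the construction succeed when $|g-\lambda P|\le2c_0\lambda$ on $T_{4L^2}$ for some $\lambda$ and $P$. In (R1) we also ask that $\ve^{\nu+1}\lambda\le\tau\le c_0\lambda$. By \eqref{slab} and the choice of $c_0$, formula \eqref{pure} then applies to $v$ and to $w$. We insert $g$ or $q$, truncated, and use Proposition \ref{integral}. In the remaining case of (R1) we have $\tau\ge c\sup_{T_{4L^2}}|g|$, and we take $F=0$.
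\end{proof}

\subsection{The iteration}
The next result raises the level as much as we wish. The new index depends only on the old one.

\begin{prop}\label{newton}
Let $\cL$ be resolvable at some positive level with index $m$. Let $\nu>0$, and let $\cC$ be a class of $2L^4$-admissible solutions. Suppose that the class
\[
\bigl\{U_{x,\rho}:\ U\in\cC,\ |x|\le L^4,\ \ve^{5\nu}\le\rho\le1\bigr\}
\]
is close to $\cL$. Then $\cC$ is resolvable at level $\nu$ with index $10m$.
\end{prop}

\begin{proof}
Take $b<\nu$ so small that $2mb$ is less than both the level of $\cL$ and the exponent of closeness.

\emph{Proof of} (R1). Let $\cC_j$ consist of the blocks $U_{x,\rho}$ with $U\in\cC$, $|x|\le L^4-jL^3$ and $\ve^{5\nu-jb}\le\rho\le1$. We show by induction on $j\le\lceil4\nu/b\rceil$ that $\cC_j$ satisfies (R1) at level $jb/4$.

Property (R1) for $\cL$, with $2\tau$ in place of $\tau$, succeeds whenever $\tau\ge\ve^{2mb}\|U\|$. This covers $j=0$. In the step from $j$ to $j+1$, it allows us to restrict to parameters with
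\[
\ve^{2\nu}\le\tau\big/\sup\nolimits_{T_{L^2}}|g|\le\ve^{3mb/2}.
\]
For these we proceed in three steps.

First, apply (R1) for $\cC_j$ to the translates $v_{x,1}$, with error $L^C\ve^{-b/4}\tau$. This gives a simple $q$ with $|v-q|\lesssim\ve^{-b/4}\tau$ for $y<1$. Set $q=g$ for $y\ge1$.

Second, apply (R2) for $\cL$ to the translates with $|x|\le1$. Here we take $w=v/(L^C\sup_{T_{L^2}}|g|)$, and divide $q$ by the same factor. For large $M$, this approximates $v$ on $B_1'\times[\ve^b,1]$ with error $\lesssim\tau+\ve^b\ve^{-b/4}\tau\lesssim\tau$.

Third, we now know $v_{0,\ve^b}$ on $T_{L^3}$ with an error $\tau'$, where $\tau\le\tau'\lesssim\tau$. Apply to it (R1) for $\cC_j$, and (R1) for $\cP$ at level $2\nu$. If either succeeds, we obtain $v(0,y)$ for $y\le\ve^b$ with error $\lesssim\tau$.

It remains to check success when $g$ is within $\tau\ge\ve^{(j+1)b/4}\|U\|$ of some $U\in\cC_{j+1}$. The first two steps succeed because the translates of $U$ lie in $\cC_j$ and are close to $\cL$. For the third, note that $U_{0,\ve^b}\in\cC_j$. If $\|U_{0,\ve^b}\|\le\ve^{b/4}\|U\|$, then $\tau'\ge\ve^{jb/4}\|U_{0,\ve^b}\|$, and the construction for $\cC_j$ succeeds. Otherwise (F2) gives $N(U,0,\ve^{b/2})\le1$, and $U_{0,\ve^b}\in\cP$ by Lemma \ref{regular}(a).

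\emph{Proof of} (R2). Let $b'\le\nu/(10m)$ be the given exponent. Decrease $b$ so that $J_0=b'/b$ is an integer. Put $J=(m+1)J_0$ and $r_j=\ve^{jb}$.

By (R1) we know $v$ at all heights with error $\lesssim\ve^{10mb'}\|v\|$. For $j\le J$ we have $\|v_{x,r_j}\|\gtrsim\ve^{3(m+1)b'}\|v\|$. So we know these blocks with relative error much smaller than $\ve^{mb}$, and $w_{x,r_j}$ is $\ve^{mb}$-compatible with $v_{x,r_j}$. Hence (R2) for $\cL$ applies to them. It succeeds if $g$ approximates a member of $\cC$.

Write $\cE_0=\cE(1)+\ve^M$ and $\cE_1=\cE(\ve^{10mb'})$. Suppose that we have an approximation of $w$, equal to $q$ for $y\ge1$, with
\[
\text{error}\lesssim\cE_0+\ve^{ib}\cE_1\qquad\text{for }y\ge r_{J-im}.
\]
For $i=0$ we can take $q$. Apply (R2) for $\cL$ successively at the scales $r_0,r_1,\dots,r_{J-(i+1)m}$. At scale $r_j$, update the approximation on $r_{j+1}\le y<r_j$. This step uses only heights $y\ge r_{j+m}\ge r_{J-im}$, and its top layer already has the improved accuracy. We obtain the same statement with $i+1$ in place of $i$. The case $i=J_0$ is (R2).
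\end{proof}

\section{Solutions with an axis}\label{s5}

We show next that a fixed solution can serve as a model, as soon as we understand its blocks away from an axis along which it is invariant.

\begin{prop}\label{axis}
Let $W=W_\ve$ be a solution in $B_3$, invariant along a subspace $E\subset\R^n$, with $\|W\|\approx1$ and $N(W,x,1)\le2+o(1)$ for $|x|\le1$. Let $\gamma>0$, $|z|\le\ve^\gamma$ and $d(x)=\dist(x,z+E)$. Suppose that, for all $\delta,T>0$, the class
\[
\bigl\{W_{x,\rho}:\ |x|\le\ve^\gamma,\ \ve^T\le\rho\le\ve^\delta d(x)\bigr\}
\]
is close to a class that is resolvable at some positive level with index $m$. Then, for every $T$, the class $\{W_{x,\rho}:|x|\le\ve^{2\gamma},\ \ve^T\le\rho\le\ve^{2\gamma}\}$ is fully resolvable. Its index depends only on $m,n,s$.
\end{prop}

By Proposition \ref{newton}, the \emph{off-axis blocks}, those with $|x|\le\ve^{3\gamma/2}$ and $\ve^T\le\rho\le\ve^\delta d(x)$, are fully resolvable with index $10m$. We first use this to show that $W$ and its Green functions are tame.

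\begin{lemma}\label{descent}
Let $Q\subset\R^n$ be simple and $\rho\ge\ve^C$. Suppose that the blocks $W_{x,\rho}$, $x\in Q$, are $L^3$-admissible and fully resolvable, with $\|W_{x,\rho}\|\ge\ve^C$. Let $w(\xi,X)$ be such that $\ve^Cw_{x,\rho}$ is $\ve^M$-compatible with $W_{x,\rho}$ for every $M$. If $W_{x,\rho}(X)$ and $w_{x,\rho}(X)$ are tame functions of $\xi$, $x\in Q$ and $X\in T_{L^3}$, then $w$ is tame on $Q\times[\ve^{C'},\rho]$ for every $C'$.
\end{lemma}

\begin{proof}
Apply (R2) with $b$ large. Let $g$ and $q$ be accurate simple approximations on $T_{L^3}$, and let $q=0$ below. The resulting error is $\lesssim\ve^{b-C}$ for $y\ge\ve^b\rho$.
\end{proof}

For $\ve^C\le H\le2\ve^{2\gamma}$, let $G_H$ be the Green function of $L_a$ in
\[
\{\dist(x,E)<1,\ |y|<H\}\setminus\{y=0,\ W=0\}.
\]
Here $W$ is extended invariantly along $E$, and $G_H$ is symmetrized in $y$.

\begin{lemma}\label{green}
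The function $W$ is tame on $B_{\ve^{7\gamma/4}}$. Moreover, let $X_*=(x_*,y_*)$ with $|x_*|\lesssim\ve^{2\gamma}$ and $\ve^C\le y_*\le2H/3$. Then $G_H(X,Y)$ and $\nabla_YG_H(X,Y)$ are tame for
\[
|X-X_*|\le y_*/10,\qquad Y=(x,y),\quad |x-x_*|\le L^3H,\quad \ve^{C'}\le y\le y_*/2 .
\]
\end{lemma}

\begin{proof}
Let $D=|Y-X_*|$. The domain of $G_H$ is invariant along $E$. So difference quotients, Caccioppoli's inequality and local boundedness give $|\p_E^jG_H|\le C_j\ve^{-C}D^{-j}$. The same argument applies to the derivatives of $G_H$ in $X$. By interior estimates, $G_H$ is smooth, jointly in $X$ and $Y$, on boxes that have sides $cD$ along $E$ and $cy$ in the other directions.

Fix $\delta>0$ and put $\rho=\ve^\delta\min\{d(x),D\}$. Splitting $D$ and $y$ dyadically, we cover the region $y\ge\rho$ by $\ve^{-C\delta}$ such boxes. The region $y<\rho$ lies below $\ve^{-C\delta}$ such boxes, of height comparable to $\rho$. There we apply Lemma \ref{descent} to off-axis blocks, with $\xi=X$. By (U) and (D), $G_H$ is tame. So is its gradient, by finite differences, since the second derivatives are at most $\ve^{-C}$.

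The same argument with $D=1$ applies to $W$. For $W$ the restriction $y\ge\ve^{C'}$ is removed by H\"older continuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{axis}]
Property (R1) follows from the tameness of $W$. Using a simple approximation of $W$, we choose $(x,\rho)$ such that $|W_{x,\rho}-g|\le2\tau$ on $T_{L^2}$ and $2\tau\ge\ve^\nu\|W_{x,\rho}\|$, and we return this block. The error bound is \eqref{slab}.

For (R2), let $C_1=(n+1)/(\beta-2s)$ and $m'=10m+4+7C_1$. Given $b$, put $r=\ve^{C_1b}$. As before, we choose $(x,\rho)$ such that $W_{x,\rho}$ matches $g$ on $T_{8L^2}$ with relative error $2\ve^{m'b}$. We then regard $v$, $w$ and $q$ as functions of the variables of $W$. By \eqref{slab},
\begin{equation}\label{near}
|v-W|\lesssim\ve^{m'b}\|W\|_{x,\rho}\qquad\text{on }B'_{4L^2\rho}(x)\times[0,2\rho].
\end{equation}
Fix $\delta>0$. Off-axis blocks are already resolvable, so we assume that $d(x)\le\ve^{-\delta}\rho$. Let $H$ be the power of $4/3$ in $(3\rho/2,2\rho]$.

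\emph{Step 1: a cutoff.} Since $W$ is tame, there is a simple set $Z$ with the following two properties. If $x'\notin Z$, then $|W_{x',r^2H}-\lambda P|\le c_0\lambda/2$ on $S_{L^3}$ for some $\lambda$ and $P$. If $x'\in Z$, this fails with $c_0/4$ in place of $c_0/2$.

By Lemma \ref{regular}(a), $N(W,x',rH)\ge1$ on $Z$. By Lemma \ref{cover}, $Z\cap B'_{4L^2\rho}(x)$ is covered by $\lesssim r^{\beta-n}$ balls of radius $rH$. Off $Z$, the corresponding block of $v$ lies in $\cP$ with the same profile, by \eqref{near} and because $\ve^{m'b}\le r^7$. Thus $w$ and $G_H$ satisfy the same boundary condition, Dirichlet or Neumann, near each point off $Z$.

Let $\chi=\chi_1(x')\chi_2(y)$. Here $\chi_1$ is the indicator function of the $2rH$-neighbourhood of $Z$, mollified at scale $rH$. The factor $\chi_2$ equals $1$ for $|y|\le rH$ and $0$ for $|y|\ge2rH$. By Proposition \ref{integral}, $\chi$ and its first two derivatives are tame.

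\emph{Step 2: a representation formula.} Let $X\in B'_\rho(x)\times[\ve^b\rho,\rho]$. Green's formula for $(1-\chi)w$ gives
\begin{equation}\label{rep}
\begin{gathered}
w(X)=\int_{\{y=H\}}\mathsf P(X,\cdot)\,w-\int_{\{y>0\}}\mathsf k(X,\cdot)\,w,\\
\mathsf k=2y^a\nabla\chi\cdot\nabla_YG_H+G_HL_a\chi .
\end{gathered}
\end{equation}
The integrals are cut off at horizontal distance $L^2\rho$ from $x$. This causes a negligible error, since $G_H$ decays exponentially in the slab. The Poisson kernel $\mathsf P$ has mass at most $1$.

On the support of $\chi$ we have $G_H\le C(\ve^bH)^{2s-n}$. Using Caccioppoli's inequality on each ball of the covering, we find
\begin{equation}\label{mass}
\int|\mathsf k|\lesssim r^{\beta-n}\,(rH)^{n-2s}\,(\ve^bH)^{2s-n}\le r^{\beta-2s}\ve^{-nb}=\ve^b .
\end{equation}
We know $w$ on the support of $\mathsf k$ with error $\lesssim\cE(\ve^{m'b})+\ve^M$. Indeed, at heights $y\ge r^2H$ we can use $q$. The lower points of the support lie over the complement of $Z$, and there we use \eqref{pure} at scale $r^2H$. Thus \eqref{rep} gives $w(X)$ with the error required in (R2).

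\emph{Step 3: complexity.} Put $\sigma=\max\{\ve^{2\delta}d(x),\ve^b\rho\}$. Split the parameters according to $H$, the dyadic size of $\sigma$, and the position of $x$ modulo $E$ up to an error $\sigma$. There are $\ve^{-C\delta}$ parts.

On each part, the set $B'_{L^3\sigma}(x)\times[\sigma,\rho]$ lies, after a translation along $E$, in $\ve^{-o(1)}$ fixed balls of the kind in Lemma \ref{green}. The kernel $\mathsf P$ is smooth there. The mass of $\mathsf k$ in $\{y<\ve^{C'}\}$ is at most $\ve^M$ if $C'$ is large. Hence Lemma \ref{green} and Proposition \ref{integral} turn \eqref{rep} into a simple approximation of $w$ on this set.

If $\sigma=\ve^b\rho$, we are done. Otherwise we continue with (R2) for the off-axis block $W_{x,\sigma}$. We use the new approximation on its top layer, and $q$ below. The closeness and compatibility needed for this follow from \eqref{near}, since $m'\ge10m+4$.

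On each part the result is simple. So the total complexity is $\ve^{-C\delta}$, and (D) completes the proof.
\end{proof}

\begin{cor}\label{halfspace}
The class $\cR$ is fully resolvable.
\end{cor}

\begin{proof}
Apply Proposition \ref{axis} with $W=h$, $E=\{x_n=0\}$, $z=0$ and $\gamma=\frac12$. The off-axis blocks lie in $\cP$. By homogeneity, every block of $h$ outside $\cP$ is a multiple of some $h_{x,\ve^2}$ with $|x|\le\ve$. Now use Lemma \ref{union}.
\end{proof}

\section{Solutions near singular points}\label{s6}

\subsection{A three-ball inequality}
We say that $v$ is \emph{quadratic at $x$ on $[\rho,R]$} if $N(v,x,r)=2+o(1)$ for $\rho\le r\le R$. All radii in this section are at least $\ve^C$. Thus $\|v\|_{x,r}/r^2$ varies in this range only by a factor $\ve^{-o(1)}$.

Let $X_0=(0,\frac12)$, and let $X_i$, for $1\le i\le n$, be $X_0$ plus half of the $i$-th coordinate vector. The next lemma is a version of Simon's three-annulus lemma \cite{Sim}.

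\begin{lemma}\label{three}
Let $v$ and $v'$ be quadratic on $[\rho,R]$, at $x$ and $x'$ respectively. Let $w$ be $\p_ev(x+\cdot)$ or $v(x+\cdot)-v'(x'+\cdot)$. Then, for $k\in\{0,1\}$ and $\rho\le r\le R$,
\[
\|w\|_{0,r}\lesssim\Bigl(\frac rR\Bigr)^{k+1}\|w\|_{0,R}+\Bigl(\frac r\rho\Bigr)^k\max_{0\le i\le kn}|w(\rho X_i)| .
\]
\end{lemma}

\begin{proof}
Fix $\sigma\in(0,\frac12)$, and put $p=k+1-\sigma$ and $p'=k+\sigma$. We claim that, for $A$ large, $\ve$ small and $\rho\le r\le R/A^2$,
\[
\|w\|_{0,r}\le\tfrac14A^{-p}\|w\|_{0,Ar}+\tfrac14A^{p'}\max_{i\le kn}|w(rX_i/A)| .
\]
If not, rescale to $r=1$, normalize by $\|w\|_{0,1}=1$, and let $\ve\to0$. By (F2) and (F3), the contact sets concentrate on at most two hyperplanes of $\R^n$. Off these, a subsequence of the $w$'s converges to a bounded $L_a$-harmonic function $w_\infty$ in $B_A$. Since $s<\frac12$, the hyperplanes have zero capacity and are removable.

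Even $L_a$-harmonic functions are smooth, so Taylor's formula gives
\[
\|w_\infty\|_{0,2}\le CA^{-k-1}\|w_\infty\|_{0,A}+CA^k\max_{i\le kn}|w_\infty(X_i/A)|\le CA^{-\sigma}.
\]
On the other hand $\|w_\infty\|_{0,2}\ge c$, because $|w|$ is subharmonic. This proves the claim.

Now let $H_0=\max_{i\le kn}|w(\rho X_i)|$ and $H_j=\|w\|_{0,A^j\rho}$ for $1\le j\le J$, where $A^J\rho\in(R/A^2,R/A]$. Then $H_j\le\frac14(A^{-p}H_{j+1}+A^{p'}H_{j-1})$ for $0<j<J$. The discrete maximum principle gives $H_j\le A^{-p(J-j)}H_J+A^{p'j}H_0$. Since $\sigma$ is arbitrary, the lemma follows.
\end{proof}

We also need a lower bound for differences. If $\|\p_ev\|_{x,4r}\lesssim\|\p_ev\|_{x,r}$ and $|\ell|\le\ve^\theta r$ with $\theta>0$, then
\begin{equation}\label{diff}
\|v(\cdot+\ell e)-v\|_{x,2r}\gtrsim|\ell|\,\|\p_ev\|_{x,r}.
\end{equation}
Indeed, the mean value inequality for $|\p_ev|$ gives a point of $B_{2r}(x)$, at height $\gtrsim r$, where $|\p_ev|\gtrsim\|\p_ev\|_{x,r}$. By interior estimates, $\p_ev$ is almost constant within distance $|\ell|$ of that point.

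\subsection{Packets}
Near a singular point we shall separate the directions in which the solution varies at full size from those in which it varies polynomially less.

\begin{dfn}
A \emph{packet} is a class $\cF$ of solutions in $B_4$, together with a subspace $V\subset\R^n$ and an exponent $\gamma>0$, such that for all $v,v'\in\cF$:
\begin{itemize}
\item[(i)] $\|v\|\approx\|v\|_{0,3}\approx1$, $N(v,0,\ve^\gamma)\ge2-o(1)$, and $N(v,x,2)\le2+o(1)$ for $|x|\le1$;
\item[(ii)] $\|v-v'\|_{0,2}\lesssim\ve^\gamma$;
\item[(iii)] $\|\p_ev\|_{0,2}\lesssim\ve^\gamma$ for $e\in V$, and $\|\p_ev\|_{0,r}\gtrsim r$ for $e\perp V$ and $\ve^\gamma\le r\le1$.
\end{itemize}
The packet is \emph{cylindrical} if its members are invariant along $E=V$. It is \emph{parabolic} if there is a unit vector $e_*\in V$ such that its members are invariant along $E=V\cap e_*^\perp$ and satisfy $\|\p_{e_*}v\|_{0,2}\lesssim\|\p_{e_*}v\|_{0,\ve^\gamma}$. We write
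\[
\cF[\gamma,T]=\bigl\{v_{x,\rho}:\ v\in\cF,\ |x|\le\ve^\gamma,\ \ve^T\le\rho\le\ve^\gamma\bigr\}.
\]
\end{dfn}

These conditions persist when $\gamma$ is decreased. By (i), $\|v\|_{x,\rho}\gtrsim\rho^2$. If $v$ is quadratic at $x$ on $[\rho,1]$, then also $\|v\|_{x,\rho}\lesssim\rho^2$ and $\|\nabla_xv\|_{x,\rho}\lesssim\rho$.

Given a packet, we fix $\eta\to0$ so slowly that Lemma \ref{regular} applies and $N(v,0,\ve^\gamma)\ge2-\eta$. We put $\kappa=\alpha_0/10$. A \emph{cylindrical library} is a union of $O(L)$ classes $\cF'[\gamma',T']$ coming from cylindrical packets with uniform bounds, together with their rotations and positive multiples. \emph{Parabolic libraries} are defined in the same way.

\begin{lemma}\label{freeze}
Let $\cF$ be a packet and $0<\theta\le\gamma$. Consider the triples $(v,x,\rho)$ with $v\in\cF$, $|x|\le\ve^\gamma$, $\rho\in[\ve^T,\ve^\gamma]$ dyadic and $N(v,x,\rho)\ge2-\eta$, which satisfy one of the following conditions:
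\begin{itemize}
\item[(a)] $\|\p_ev\|_{x,\rho}\lesssim\ve^\theta\rho$ for $e\in E=V$;
\item[(b)] the same bound holds for $e\in E=V\cap e_*^\perp$, for some unit vector $e_*\in V$ with $\|\p_{e_*}v\|_{x,\rho}\ge\ve^{\kappa\theta}\rho$.
\end{itemize}
Then the blocks $v_{x,r}$ with $\ve^{\kappa\theta}\rho\le r\le\rho$ are close to a cylindrical library in case {\rm(a)}, and to a parabolic library in case {\rm(b)}.
\end{lemma}

\begin{proof}
For $\rho\le r\le1$ we have
\begin{equation}\label{grad}
\|\p_ev\|_{x,r}\lesssim\ve^\gamma r+\|\p_ev\|_{x,\rho}\quad(e\in V),\qquad \|\p_ev\|_{x,r}\gtrsim r\quad(e\perp V).
\end{equation}
The first bound is Lemma \ref{three} with $k=0$. The second follows from (iii) if $r\ge\ve^{\gamma/2}$. For smaller $r$, use Lemma \ref{three} with $k=1$ and the radii $r$, $\ve^{\gamma/2}$, $1$.

Let $R=\ve^{-\kappa\theta}\rho$ and $u=R^{-2}v_{x,R}$. Then $|\p_eu|\lesssim\ve^\theta$ on $B_{L^3}$ for $e\in E$. Solve the zero obstacle problem in $B_5\cap(E^\perp\times\R)$ with boundary values $u$, and extend the result $W$ invariantly along $E$. As in \eqref{slab}, comparison on a cylinder of length $L^2$ gives $|u-W|\lesssim\ve^\theta$ on $B_5$. Hence $|\nabla_x(u-W)|\lesssim\ve^{5\kappa\theta}$ on $B_4$. The blocks in the statement are therefore close to multiples of the blocks $W_{0,r/R}$.

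We claim that, for fixed $\rho$, the functions $W$ form a packet with exponent $\kappa\theta$. Property (i) is inherited from $u$, and (iii) follows from \eqref{grad}. For (ii), Lemma \ref{three} with $k=1$ gives
\[
\|v(x+\cdot)-v'(x'+\cdot)\|_{0,2R}\lesssim R^2\ve^\gamma+R\rho\lesssim\ve^{\kappa\theta}R^2 .
\]
In case (a) this packet is cylindrical. In case (b), rotate within $V$ so that $e_*$ becomes a fixed vector; by (iii), this preserves (ii). Finally, \eqref{grad} gives $\|\p_{e_*}u\|_{0,2}\lesssim\|\p_{e_*}u\|_{0,\ve^{\kappa\theta}}$. The last norm is at least $\ve^{2\kappa\theta}$, so the same inequality holds for $W$.
\end{proof}

Now let $\cF$ be cylindrical or parabolic, and let $v\in\cF$. Choose a point $z_v$ with $|z_v|\le\ve^\gamma$ that minimizes the lower semicontinuous function
\[
x\mapsto\inf\{\rho\le1:N(v,x,\rho)\ge2-\eta\}.
\]
Let $r_v\le\ve^\gamma$ be the minimum, and let $d_v(x)=\dist(x,z_v+E)$. The next lemma says that $v$ is simpler away from this axis.

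\begin{lemma}\label{offaxis}
For all $\delta,T>0$, the class
\[
\bigl\{v_{x,r}:\ v\in\cF,\ |x|\le\ve^\gamma,\ \ve^T\le r\le\ve^\delta\max\{d_v(x),r_v\}\bigr\}
\]
is close to $\cR$ if $\cF$ is cylindrical. If $\cF$ is parabolic, it is close to the union of $\cR$ and a cylindrical library.
\end{lemma}

\begin{proof}
We may assume $\delta\le\gamma$. Let $\rho$ be the largest dyadic number not exceeding $\ve^{-\kappa\delta/2}r$. If $N(v,x,\rho)<2-\eta$, Lemma \ref{regular}(b) applies. Otherwise $r_v\le\rho$. So $v$ is quadratic on $[\rho,1]$ both at $x$ and at $z=z_v$, and $d_v(x)\ge\ve^{-\delta/2}\rho$.

After moving $x$ along $E$, write $x-z=\zeta+\ell e_*$ with $\zeta\perp V$. Let $\lambda=\|\p_{e_*}v\|_{0,2}$ and $\rho_*=(\lambda|\ell|)^{1/2}\lesssim\ve^\gamma$. In the cylindrical case, set $\ell=\lambda=0$. We claim that
\begin{equation}\label{claim}
|\zeta|\lesssim\rho\qquad\text{and}\qquad\rho_*\lesssim\rho .
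\end{equation}
In the cylindrical case this contradicts $d_v(x)\ge\ve^{-\delta/2}\rho$. In the parabolic case it gives $\lambda\lesssim\ve^{\delta/2}\rho$, and Lemma \ref{freeze}(a) applies with $\theta=\delta/2$.

To prove \eqref{claim}, write $w=v(x+\cdot)-v(z+\cdot)=w_1+w_2$, where
\[
w_1=v(x+\cdot)-v(x-\zeta+\cdot),\qquad w_2=v(z+\ell e_*+\cdot)-v(z+\cdot).
\]
We have $\|w_2\|\le\rho_*^2$. Lemma \ref{three} with $k=1$ gives
\begin{equation}\label{wbound}
\|w\|_{0,\sigma}\lesssim\sigma^2(|\zeta|+\rho_*^2)+\sigma\rho\qquad\text{for }\rho\le\sigma\le1 .
\end{equation}
Let $R=\ve^{\gamma/2}$. By (iii) and \eqref{diff}, $\|w_1\|_{0,2R}\gtrsim|\zeta|R$. Comparing with \eqref{wbound}, we get
\[
|\zeta|\lesssim\rho+\rho_*^2/R\lesssim\rho+\ve^{\gamma/2}\rho_* .
\]

So it suffices to show that $\rho_*\lesssim\rho$. Suppose instead that $\rho\le\ve^\theta\rho_*$ along a sequence, with $0<\theta\le\gamma/2$. Then $|\zeta|\lesssim\ve^\theta\rho_*$. Put $\sigma=\ve^{-\theta/4}\rho_*$. By \eqref{wbound} and $\|w_1\|_{0,\sigma}\lesssim|\zeta|\sigma$,
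\[
\|w_2\|_{0,\sigma}\lesssim\ve^{\theta/2}\rho_*^2 .
\]
Since $\|w_2\|\le\ve^{\theta/2}\sigma^2$, the solution $v$ is also quadratic at $z+\ell e_*$ on $[\sigma,1]$. Lemma \ref{three} with $k=0$ now gives $\|w_2\|_{0,2R}\lesssim(R+\ve^{\theta/2})\rho_*^2$. But the packet is parabolic, so \eqref{diff} gives $\|w_2\|_{0,2R}\gtrsim\lambda|\ell|=\rho_*^2$. This is a contradiction.
\end{proof}

We can now prove the main result of this section.

\begin{thrm}\label{packet}
For every packet $\cF$ and every $T$, the class $\cF[\gamma,T]$ is fully resolvable, with an index depending only on $n$ and $s$.
\end{thrm}

\begin{proof}
Since $\gamma$ can be decreased, it suffices to treat $\cF[2\gamma,T]$. Fix a level $\nu$. The blocks that appear in Proposition \ref{newton} then belong to $\cF[\gamma,T']$, where $T'=T+5\nu$.

\emph{Step 1: cylindrical packets.} Fix $\delta<\gamma/4$. For $v\in\cF$, let $r$ be the least dyadic number with $r\ge\max\{r_v,\ve^{T'}\}$. Group the members of $\cF$ according to $r$ and to the numbers $r^{-2}v(z_v+rX_i)$, $0\le i\le n$, up to an error $\ve^{4\delta}$. There are $\ve^{-C\delta}$ groups. By Lemma \ref{union}(b) it suffices to treat one group, with an index independent of $\delta$.

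Choose a member $W$ of the group. Apply Lemma \ref{offaxis}, Corollary \ref{halfspace} and Proposition \ref{axis}, with $\gamma/3$ in place of $\gamma$. They show that the blocks $W_{x,\rho}$ with $|x|\le\ve^{2\gamma/3}$ and $\ve^{T'}\le\rho\le\ve^{2\gamma/3}$ form a fully resolvable class $\mathcal W$. For any $v$ in the group, Lemma \ref{three} gives
\begin{equation}\label{group}
\|v(z_v+\cdot)-W(z_W+\cdot)\|_{0,\sigma}\lesssim\ve^{4\delta}\sigma^2\qquad\text{for }r\le\sigma\le1 .
\end{equation}

Consider a block $v_{x,\rho}\in\cF[\gamma,T']$. If $\rho\le\ve^\delta\max\{d_v(x),r_v\}$, it is close to $\cR$ by Lemma \ref{offaxis}. Otherwise, move $x$ along $E$ so that $|x-z_v|=d_v(x)$, and take $\sigma=4\ve^{-\delta}\rho$ in \eqref{group}. This shows that the block is within $\ve^{2\delta-o(1)}\rho^2$ of a member of $\mathcal W$ on $S_{L^3}$, while its size is $\gtrsim\rho^2$. So all the blocks are close to $\cR\cup\mathcal W$, and Proposition \ref{newton} applies.

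\emph{Step 2: parabolic packets.} By Step 1 and Lemma \ref{union}, cylindrical libraries are fully resolvable with a fixed index. We repeat Step 1, replacing $\cR$ by its union with the cylindrical library given by Lemma \ref{offaxis}.

\emph{Step 3: general packets.} Let $v_{x,r}$ be one of the blocks that appear in Proposition \ref{newton}. Let $\rho$ be the largest dyadic number not exceeding $\ve^{-\kappa^2\gamma}r$. If $N(v,x,\rho)<2-\eta$, the block is close to $\cR$. Otherwise, let
\[
E=\{\zeta\in V:\ \zeta\cdot\nabla_xv(x+\rho X_0)=0\}.
\]
Lemma \ref{three} with $k=0$ gives $\|\p_ev\|_{x,\rho}\lesssim\ve^\gamma\rho$ for $e\in E$. Either $E=V$, or $E=V\cap e_*^\perp$ for a unit vector $e_*\in V$.

If $E\neq V$ and $\|\p_{e_*}v\|_{x,\rho}\ge\ve^{\kappa\gamma}\rho$, then Lemma \ref{freeze}(b) applies with $\theta=\gamma$. In all other cases Lemma \ref{freeze}(a) applies with $\theta=\kappa\gamma$. So all the blocks are close to the union of $\cR$, a cylindrical library and a parabolic library. We conclude by Steps 1 and 2 and Proposition \ref{newton}.
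\end{proof}

\section{Proof of the main results}\label{s7}

We return to \eqref{pb}. Modifying $\vf$ in $\{\vf\le0\}$, we may assume that it has compact support. Fix $I=[t_1,t_2]$. Enlarging $K$, we may assume that $K\subset\{\vf>0\}$ is a finite union of closed cubes whose interior contains $\{\vf\ge t_1/2\}$.

Let $\tilde u_t$ be the extension of $u_t$ from \cite{CS}, let $\mu_t$ be its flux, and put
\[
\Phi_t(x,y)=\tilde u_t(x,y)-\vf(x)+t .
\]
The function $\mu_t$ is a multiple of $(-\Delta)^su_t$. It is supported in $\Lambda_t\subset\{\vf\ge t_1\}$. The functions $\tilde u_t$ and $y^a\p_y\tilde u_t$ are bounded and H\"older continuous near $K$, uniformly in $t\in I$ \cite{Si,CSS}.

\subsection{Monotonicity and nondegeneracy}
Part (b) of the next lemma is essentially contained in \cite{BFR}.

\begin{lemma}\label{nondeg}
Let $t<t'$ be in $I$, let $x$ be near $K$, and let $r,y>0$ be small.
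\begin{itemize}
\item[(a)] We have $c(t'-t)y^{2s}\le\Phi_{t'}(x,y)-\Phi_t(x,y)\le t'-t$.
\item[(b)] If $B'_{r/2}(x)\subset\Lambda_t$, then $\mu_t(x)\ge cr^{2-2s}$. Otherwise $\sup_{B_r'(x)}\Phi_t\ge cr^2$.
\end{itemize}
\end{lemma}

\begin{proof}
By comparison, $0\le u_t-u_{t'}\le t'-t$. This difference is $s$-harmonic outside $K$ and tends to zero at infinity. So it is at most $(t'-t)/2$ outside a fixed ball, and the Poisson formula gives (a).

For (b), note that $u_t=c|\cdot|^{2s-n}*\mu_t$, and that $\int\mu_t\ge\int\mu_{t_2}>0$ because $u_t\ge u_{t_2}$. Outside $\Lambda_t$ we have $\Delta u_t=c|\cdot|^{2s-n-2}*\mu_t$. By \eqref{hyp}, it follows that $\Delta_x\Phi_t(\cdot,0)\ge c$ there, near $K$. The usual maximum principle argument gives the second alternative.

In the first alternative, $(-\Delta)^{1-s}\mu_t=-c\Delta\vf\ge0$ in $B'_{r/2}(x)$. The Poisson kernel of this ball then gives $\mu_t(x)\ge cr^{2-2s}$.
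\end{proof}

\subsection{Reduction to zero obstacle}
Let $D=D(\ve)$ be an integer tending to infinity slowly. Put $R_0=\ve^{D^{-1/2}}$ and $R_1=\ve^{D^{-1/4}}$, so that $R_0\approx R_1\approx1$. Cover $K$ by $\ve^{-o(1)}$ balls $B'_{R_1}(x_0)$.

For each $x_0$, let $\tilde\vf$ be the even $L_a$-harmonic polynomial that extends the Taylor polynomial of $\vf$ of degree $D$ at $x_0$; see \cite[Lemma 5.2]{GR}. If $D$ grows slowly enough, $\tilde u_t-\tilde\vf+t$ solves the thin obstacle problem in $B_{R_0}(x_0)$ with a negligible obstacle. By comparison, it differs negligibly from a solution $v_t$ with zero obstacle. By interpolation, $\mu_t$ and $\mu_{v_t}$ also differ negligibly in $B'_{R_0/2}(x_0)$.

Lemma \ref{nondeg}(b) and (F1) give $\|v_t\|_{x,r}\ge cr^2$ for $|x-x_0|\le R_0/4$ and $\ve^C\le r\le R_0/4$. Since $v_t$ is bounded and $\log R_1/\log R_0\to\infty$, (F2) yields
\begin{equation}\label{freq}
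N(v_t,x,R_1)\le2+o(1)\qquad\text{for }t\in I,\ |x-x_0|\le R_0/4 .
\end{equation}

\begin{prop}\label{all}
For all $\delta_0,T>0$, the blocks $(v_t)_{x,\rho}$ with $t\in I$, $|x-x_0|\le2R_1$ and $\ve^T\le\rho\le\ve^{\delta_0}$ form a fully resolvable class.
\end{prop}

\begin{proof}
By Lemma \ref{union}(b), we may fix $\delta<\delta_0$ and restrict to $|t-t_*|\le\ve^\delta$ and $|x-x_*|\le\ve^\delta$. By (U) we may pass to subsequences. So we assume that $N(v_{t_*},x_*,\ve^{\delta/5})$ converges. By Lemma \ref{nondeg}(a) and (F1), $N(v_t,x,\ve^{\delta/5})$ has the same limit for all these $t$ and all $|x-x_*|\lesssim\ve^\delta$.

If the limit is less than $2$, we conclude by Lemma \ref{regular}, Corollary \ref{halfspace} and Proposition \ref{newton}. Otherwise, by \eqref{freq}, each $v_t$ is quadratic at $x_*$ on $[\ve^{\delta/5},R_1]$. Put $R=\ve^{\delta/10}$ and $U_t=R^{-2}(v_t)_{x_*,R}$. We claim that the $U_t$ form a packet, for some $\gamma\le\delta/10$. Theorem \ref{packet} then completes the proof.

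Properties (i) and (ii) are clear. Let $\lambda_i\lesssim1$ be the eigenvalues of the quadratic form $e\mapsto\int_{B_3}|y|^a(\p_eU_{t_*})^2$. Along a subsequence, each $\log\lambda_i/\log\ve$ has a limit in $[0,\infty]$. Let $V$ be spanned by the eigenvectors for which this limit is positive.

By (F1), for small $\gamma$ and all $t$ under consideration, we have $\|\p_eU_t\|_{0,2}\lesssim\ve^\gamma$ if $e\in V$, and $\|\p_eU_t\|_{0,3}\gtrsim1$ if $e\perp V$. In the second case, Lemma \ref{three} with $k=1$ and the radii $r$, $3R$, $R_1$ gives
\[
R\lesssim R^2+(R/r)\|\p_ev_t\|_{x_*,r}\qquad\text{for }\ve^{\delta/5}\le r\le R .
\]
This proves (iii).
\end{proof}

\subsection{Dependence on the parameter}
So far we can descend from given values above the thin space. It remains to show that these values depend tamely on $t$.

\begin{prop}\label{tame}
The function $\tilde u_t(x,y)$ is tame on $I\times K\times[0,\ve]$.
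\end{prop}

\begin{proof}
By (U) and (D), we may fix $\delta\in(0,1)$ and restrict $t$ to an interval $J\ni t_*$ of length $\ve^\delta$. Let $G$ be the Green function of $L_a$ in $\R^{n+1}\setminus\Lambda_{t_*}$, and let $\omega$ be the capacitary potential of $\Lambda_{t_*}$. After normalization, and away from the pole, both are $\ve^M$-compatible with the blocks of $v_{t_*}$ for every $M$.

The proof of Lemma \ref{green} applies with $E=\{0\}$ and $d\equiv1$, using Proposition \ref{all} in place of the off-axis blocks. It shows that $\tilde u_{t_*}$ and $\omega$ are tame on $K\times[\ve^{C'},1]$. It also shows that $G(X,Y)$ and $\nabla_YG(X,Y)$ are tame for $|X-X_*|\le y_*/10$ and $Y\in K\times[\ve^{C'},y_*/2]$.

Put $r=\ve^{\delta/10}$. Define $Z$ and $\chi$ from the solutions $v_{t_*}$ as in Step 1 of the proof of Proposition \ref{axis}, with $H=1$, taking the union of the sets $Z$ over the centres $x_0$. On $Z$ we have $\Phi_{t_*}(\cdot,0)\lesssim r$, so $Z$ stays away from $\p K$.

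The blocks at scale $r^2$ have size at least $cr^4$, which is much larger than $\ve^\delta$. Hence the sets $\Lambda_t$, $t\in J$, agree near every point off $Z$. Therefore the function $w_t=\tilde u_t-\tilde u_{t_*}+(t-t_*)\omega$ satisfies the same boundary conditions as $G$ off $Z$. It also vanishes at infinity.

Let $\rho=\ve^{\delta'}$, with $\delta'$ small. As in \eqref{rep} and \eqref{mass}, for $X$ at height at least $\rho$ we have
\begin{equation}\label{global}
w_t(X)=-\int\mathsf k(X,\cdot)\,w_t,\qquad \int|\mathsf k|\lesssim r^{\beta-2s}\rho^{-n}\le\ve^{2\sigma}.
\end{equation}
Here $\sigma=(\beta-2s)\delta/40$ does not depend on $\delta'$.

Suppose that $\tilde u_t$ has a simple approximation on $J\times K\times[0,2r]$ with error $O(\ve^\nu)$. This is trivially true for $\nu=0$. Fix $x_1\in K$. By \eqref{global} and Proposition \ref{integral}, $\tilde u_t$ has a simple approximation on $J\times B'_{2L^3\rho}(x_1)\times[\rho,2\rho]$ with error $\lesssim\ve^{\nu+2\sigma}$. The same is then true of $v_t$.

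By Proposition \ref{all} and (R1), we get a simple approximation on $J\times B_\rho'(x_1)\times[0,\rho]$ with error $\ve^{\nu+\sigma}$. The set $K$ is covered by $C\ve^{-n\delta'}$ such balls, and $\rho\ge2r$. Applying (U) and (D) with respect to $\delta'$, we recover our assumption with $\nu+\sigma$ in place of $\nu$. Finitely many repetitions reach any given $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx} and Corollary \ref{comp}]
The theorem is the case $y=0$ of Proposition \ref{tame}.

Since $y^a\p_y\tilde u_t$ is H\"older continuous, the quotients $2s\,y^{-2s}(u_t(x)-\tilde u_t(x,y))$ with $y=\ve^C$ show that $\mu_t$ is tame as well. Let $f$ be a simple function within $\ve^2$ of $\mu_t$ on $K$. The set $\{x\in K:f>\ve^2\}$ lies in $\Lambda_t$ and has $\ve^{-o(1)}$ components. By Lemma \ref{nondeg}(b), it contains the centre of every ball of radius $\ve$ in $\Lambda_t$. This proves the corollary.
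\end{proof}

We finally combine Proposition \ref{tame} with the simplest case of the ``cleaning'' argument of \cite{FRS,FR}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $t\in I$, and let $x\in\Gamma_t$ be a point that is not regular. Then $x$ has frequency $2$ by \cite{BFR}. The generalized Almgren formula gives $\|\Phi_t\|_{x,r}\le Cr^2$, with $C$ independent of $x$ and $t$; see \cite[Proposition 6.1, Lemmas 6.4 and 8.1]{GR}.

By Proposition \ref{tame} and the smoothness of $\vf$, there is a simple function $f(t,x)$ within $\ve^2$ of $\Phi_t(x,\ve)$ on $I\times K$. For a large constant $C_2$, the simple set
\[
\mathcal Z=\bigl\{(t,x):\ t\in I,\ \overline{B'_\ve}(x)\subset K,\ |f(t,\cdot)|\le C_2\ve^2\text{ on }\overline{B'_\ve}(x)\bigr\}
\]
contains all the pairs $(t,x)$ above. By Lemma \ref{nondeg}(a),
\begin{equation}\label{clean}
(t,x),(t',x')\in\mathcal Z,\quad|x-x'|\le\ve\qquad\Longrightarrow\qquad|t-t'|\le C\ve^{2-2s}.
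\end{equation}

Choose a simple section $t\mapsto x(t)$ over the projection of $\mathcal Z$ onto $I$. This projection splits into $\ve^{-o(1)}$ points and intervals, on each of which all coordinates of $x(t)$ are continuous and monotone. On such an interval the curve $x(t)$ has length at most $C$. So the interval can be cut into $C/\ve$ parts, on each of which $x(t)$ moves by at most $\ve$. By \eqref{clean}, the interval has length at most $C\ve^{1-2s}$.

Thus $\mathcal S\cap I$ is covered by $\ve^{-o(1)}$ intervals of length $C\ve^{1-2s}$. Since $s<\frac12$, this set and its closure have upper Minkowski dimension zero. For $t\notin\mathcal S$ every free boundary point is regular, and $\Gamma_t$ is $C^\infty$ by \cite{JN,KRS}.
\end{proof}

\end{document}
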